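\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\hW}{\widehat W}
\newcommand{\Gr}{\mathfrak{G}}

\begin{document}

\title{On the growth of lacunary hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

For a group $G$ with a finite generating set $S$, let $v_{G,S}(r)$ be the number of elements of length at most $r$. This function is submultiplicative, so the growth rate $\omega(G,S)=\lim v_{G,S}(r)^{1/r}$ exists and equals $\inf v_{G,S}(r)^{1/r}$. The growth of $G$ is {\em exponential} if $\omega(G,S)>1$. It is {\em intermediate} if $\omega(G,S)=1$ and $v_{G,S}$ has no polynomial upper bound.

The group $G$ is {\em lacunary hyperbolic} if one of its asymptotic cones is an $\mathbb R$-tree. By \cite[Theorem 1.1]{OOS}, this holds exactly when $G$ is the direct limit of epimorphisms $G_1\to G_2\to\dots$ which respect the generators and have the following property: the Cayley graph of $G_i$ is $\delta_i$-hyperbolic, the map $G_i\to G_{i+1}$ is injective on the ball of radius $r_i$, and $\delta_i/r_i\to 0$.

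Olshanskii, Osin and Sapir asked in \cite[Section 7]{OOS} whether a lacunary hyperbolic group which is not virtually cyclic must have exponential growth. This is so for finitely presented groups, since these are hyperbolic by the appendix of Kapovich and Kleiner to \cite{OOS}. It is also so for the elementary amenable examples of \cite{OOS}, by Chou's theorem \cite{Ch}. In the other direction, Kassabov and Pak \cite{KP} found groups of intermediate growth which grow almost exponentially at some scales, and Sauer and Schesler \cite{SS} recently found an acylindrically hyperbolic group whose growth is exponential but not uniformly so. Neither result answers the question. In a counterexample the rates $\omega(G_i,S)$ must tend to $1$ (compare \cite[Question 2.1]{Os}). But a sequence of groups with small growth rates is not enough: the $G_i$ must also be quotients of one another, with a single generating set.

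We show that the answer is negative.

\begin{theorem}\label{t1}
There is a finitely generated lacunary hyperbolic group $G$ of intermediate growth. It can be chosen to be a residually finite torsion group. Moreover, given a function $f\ge 1$ with $\log f(r)=o(r)$, one can arrange that each of the inequalities
$$v_{G,S}(r)\le \exp(r^{0.77}),\qquad v_{G,S}(r)\ge f(r)$$
holds for infinitely many $r$.
\end{theorem}

Theorem \ref{t1} follows from two results about a family of virtually right-angled Coxeter groups. Let $A$ be the elementary abelian group of order $16$ with basis $a,b,c,d$. Let $I$ be a finite set. For each two-element subset ({\em pair}) $e\subset I$ take a copy $A_e=\{t_e: t\in A\}$ of $A$, and put
$$W_I=\langle A_e,\ e\subset I\mid [A_e,A_{e'}]=1 \text{ if } e\cap e'=\emptyset\rangle,\qquad \hW(I)=W_I\rtimes\Sym(I),$$
where $\sigma t_e\sigma^{-1}=t_{\sigma e}$. For $J\subset I$, killing all $A_e$ with $e\not\subset J$ gives a retraction $\pi_J\colon W_I\to W_J$. We say that the elements of $\hW(J)\le\hW(I)$ are {\em supported on} $J$. Elements supported on disjoint sets commute. The {\em standard generators} of $\hW(I)$ are all the permutations and all the elements $a_e,b_e,c_e,d_e$.

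In the next two theorems $\Omega$ is a set of $n\ge 6$ elements. For $J\subset\Omega$, we denote by $M_J$ the intersection of the kernels of all homomorphisms $W_J\to\Sym(2n)$. It has finite index in $W_J$, and $M_J\le M_I$ for $J\subset I$.

\begin{theorem}\label{t2}
The group $\hW(\Omega)$ has a residually finite hyperbolic quotient $\Gamma(\Omega)$ whose kernel lies in the normal closure of the subgroups $M_J$, $J\subsetneq\Omega$.
\end{theorem}

Let $\alpha\approx 0.7674$ be the exponent in the known upper bound for the growth of the first Grigorchuk group (see \cite{BE}).

\begin{theorem}\label{t3}
There are finite sets $\Omega_m$, homomorphisms $\varphi_m\colon\hW(\Omega)\to\hW(\Omega_m)$ $(m\ge1)$ which kill $M_J$ for all $J\subsetneq\Omega$, and a constant $C$, with the following properties.

{\rm(1)} For all large $m$, we have $|\Omega_m|\ge 6$ and the image of $\varphi_m$ has finite index.

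{\rm(2)} Given $R\ge 2$, for all large $m$ the map $\varphi_m$ takes at most $\exp(CR^\alpha\log R)$ values on the ball of radius $R$ in the standard generators.

{\rm(3)} Given $g\in\hW(\Omega)$, for all large $m$ the element $\varphi_m(g)$ has finite order.
\end{theorem}

The plan of the construction resembles one in the paper of Olshanskii and Sapir on $k$-free-like groups \cite{OS}. They obtain a torsion group as a limit of hyperbolic groups. At each step they choose new generators, separated by long powers so that they do not interact within a prescribed radius. Then they pass to a quotient which preserves a large ball and gives one more element finite order. Their separated generators look free, and their limit is non-amenable. Our scheme is similar, with the opposite local model: our separated generators commute, so that the group locally grows slowly.

The slow local model is due to Bartholdi and Erschler \cite{BE,BE2}. Placing generators at the two ends of a Schreier graph of the Grigorchuk group, and using commutation of elements with disjoint supports, is taken from \cite{SS}. Preserving a ball by means of a diagonal product with a finite group is familiar from \cite{KP}. The proof of Theorem \ref{t2} adapts Otto's amalgamation chains \cite{Ot} to groups with commutation relations, and uses the hyperbolicity criterion of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}.

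\proof[Proof of Theorem \ref{t1}.]
We construct epimorphisms $G_1\to G_2\to\dots$, where $G_i$ is a subgroup of finite index in $F_{i-1}\times\Gamma(\Omega^{(i)})$, the group $F_{i-1}$ is finite, and $|\Omega^{(i)}|\ge6$. By Theorem \ref{t2}, such a group $G_i$ is hyperbolic and residually finite. Start with $|\Omega^{(1)}|=6$, $F_0=1$ and $G_1=\Gamma(\Omega^{(1)})$. Fix a finite generating set $S$ of $G_1$ and an enumeration $w_1,w_2,\dots$ of $G_1$. We use the same letters for the images in the groups $G_i$.

Suppose that $G_i$ is constructed, and put $\Omega=\Omega^{(i)}$. The maps $\varphi_m$ of Theorem \ref{t3} factor through $\Gamma(\Omega)$. So for large $m$ the group $G_i$ maps onto a subgroup of finite index in $\hW(\Omega_m)$. Since $\hW(\Omega_m)$ contains $A*A$, the group $G_i$ has exponential growth.

Let $\delta_i\ge1$ be a hyperbolicity constant of $G_i$ with respect to $S$. Choose $r_i\ge i\delta_i$ such that $v_{G_i,S}(r_i)\ge f(r_i)$. Then choose a finite quotient $G_i\to F_i$ which is injective on the ball of radius $r_i$, and through which the projection $G_i\to F_{i-1}$ factors.

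Let $\psi_m$ be the composition $G_i\to\Gamma(\Omega)\to\hW(\Omega_m)\to\Gamma(\Omega_m)$. By Theorem \ref{t3}(2), there is a constant $C_i$ such that, for each $R\ge2$ and all large $m$, the map $\psi_m$ takes at most $\exp(C_iR^\alpha\log R)$ values on the $S$-ball of radius $R$. Since $\alpha<0.77$, we can choose $R_i>i$ with
$$|F_i|\exp(C_iR_i^\alpha\log R_i)\le\exp(R_i^{0.77}).$$
Now take $m$ so large that the above bound holds for $R=R_i$, the image of $\psi_m$ has finite index, and $\psi_m(w_i)$ has finite order. Put $\Omega^{(i+1)}=\Omega_m$, and let $G_{i+1}$ be the image of $G_i$ in $F_i\times\Gamma(\Omega_m)$. This subgroup has finite index. In it $w_i$ has finite order, and $v_{G_{i+1},S}(R_i)\le\exp(R_i^{0.77})$.

Let $G$ be the direct limit. The map $G_i\to F_i$ factors through every later $G_j$, hence through $G$. Therefore the ball of radius $r_i$ in $G_i$ injects into $G$, and further into $F_i$. It follows that $G$ is infinite, residually finite and lacunary hyperbolic, and that $v_{G,S}(r_i)\ge f(r_i)$. It is a torsion group by construction. Finally $v_{G,S}(R_i)\le\exp(R_i^{0.77})$ for all $i$, so $\omega(G,S)=1$. An infinite finitely generated torsion group is not virtually nilpotent, so by Gromov's theorem \cite{Gr} the growth of $G$ is not polynomial.
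\endproof

To prove Theorem \ref{t2}, we shall make all the groups $W_J$, $J\subsetneq\Omega$, finite, by induction on $|J|$. We first describe the inductive hypothesis. It consists of four conditions (A)--(D), which depend on an integer $r$ with $0\le r\le n-1$.

\medskip
(A) {\em For every $I\subset\Omega$ with $|I|\le r$, a normal subgroup $N_I$ of finite index in $W_I$ is given. We have $N_I\le M_I$ and $\sigma N_I\sigma^{-1}=N_{\sigma I}$ for $\sigma\in\Sym(\Omega)$. For $J\subset I$ we have $N_J\le N_I$ and $\pi_J(N_I)\le N_J$.}
\medskip

Put $P_I=W_I/N_I$. By (A), $P_J$ is a subgroup of $P_I$, and $\pi_J$ induces a retraction $\pi_J\colon P_I\to P_J$. In particular $P_J\cap P_{J'}=P_{J\cap J'}$. Consider the finite $P_I$-set
$$X_I=\bigsqcup_{j\in I}P_I/P_{I\setminus j}.$$
The points of the $j$-th part have {\em type} $j$, and $v_j$ denotes its trivial coset. For $J\subset I$ we identify $X_J$ with $P_J\{v_j:j\in J\}\subset X_I$. The formula $\pi_J(gv_j)=\pi_J(g)v_j$ defines a map from the set of points with types in $J$ onto $X_J$. This map is the identity on $X_J$, and $\pi_J(gx)=\pi_J(g)\pi_J(x)$.

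A {\em flat} in $X_I$ is a set $gX_J$ with $g\in P_I$ and $J\subset I$. Its {\em rank} is $|J|$, and it is {\em proper} if $J\ne I$. The empty set and all singletons are flats. If $gX_K\subset X_J$, then $K\subset J$ and $gX_K=\pi_J(g)X_K$. Thus the flats of $X_I$ inside $X_J$ are exactly the flats of $X_J$, and a flat strictly contained in another one has smaller rank.

\medskip
(B) {\em For $|I|\le r$, the intersection of two flats in $X_I$ is a flat.}
\medskip

For $Y\subset X_I$, let $F(Y)$ be the free product of copies $A_x$ of $A$, $x\in Y$. For $Z\subset Y$, let $\rho_Z\colon F(Y)\to F(Z)$ be the retraction which kills all $A_x$ with $x\notin Z$.

Let $i\in\Omega\setminus I$. The group $W_{I\cup i}$ is obtained from $W_I$ by adding the groups $A_{\{i,j\}}$, $j\in I$, and the relations $[A_{\{i,j\}},W_{I\setminus j}]=1$. Hence
\begin{equation}\label{e1}
W_{I\cup i}/\langle\!\langle N_I\rangle\!\rangle=F(X_I)\rtimes P_I,\qquad\text{where } A_{gv_j}=gA_{\{i,j\}}g^{-1}.
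\end{equation}
These identifications are compatible with inclusions $J\subset I$.

If $|J|\le r-1$, let $R_J$ be the image of $N_{J\cup i}$ in $F(X_J)\rtimes P_J$. By (A), it is a $P_J$-invariant normal subgroup of finite index in $F(X_J)$, and it does not depend on $i$. For a flat $Y=gX_J$ put
$$R_Y=gR_Jg^{-1}\le F(Y),\qquad Q_Y=F(Y)/R_Y.$$
This does not depend on $g$, because an element $h$ preserving $X_J$ acts on $X_J$ in the same way as $\pi_J(h)\in P_J$. Note that $P_{J\cup i}=Q_{X_J}\rtimes P_J$.

\medskip
(C) {\em If $Z\subset Y$ are flats and $Y$ has rank at most $r-1$, then $R_Z\le R_Y$ and $\rho_Z(R_Y)\le R_Z$.}
\medskip

Thus $Q_Z$ is a subgroup of $Q_Y$, with retraction $\rho_Z$. For flats $Z,Z'\subset Y$ we obtain
\begin{equation}\label{e2}
\rho_Z(Q_{Z'})=Q_{Z\cap Z'},\qquad Q_Z\cap Q_{Z'}=Q_{Z\cap Z'}.
\end{equation}

\begin{definition}\label{d}\rm
Let $X$ be a flat of rank at most $r$. Let $Y_1,\dots,Y_k$ be flats strictly contained in $X$, and let $q_s\in Q_{Y_s}$ be elements such that
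\begin{equation}\label{e3}
q_s\notin Q_{Y_{s-1}\cap Y_s}\,Q_{Y_s\cap Y_{s+1}}\qquad(1<s<k).
\end{equation}
The {\em chain over $X$} with these data is the following finite set. Take the disjoint union of the {\em pieces} $Q_{Y_1},\dots,Q_{Y_k}$. For each $s<k$ and $h\in Q_{Y_s\cap Y_{s+1}}$, identify the point $q_sh$ of the $s$-th piece with the point $h$ of the $(s+1)$-st piece.
\end{definition}

Condition (\ref{e3}) says that the two gluing sets in each piece are disjoint. So the pieces embed in the chain, and only consecutive pieces meet. The group $F(X)$ acts on the chain from the right. Namely, $A_x$ acts by right multiplication on each piece $Q_{Y_s}$ with $x\in Y_s$, and fixes the points lying in no such piece. The two possible definitions agree on the intersection of two pieces. If we lift each $q_s$ to $F(Y_s)$, then
\begin{equation}\label{e4}
q_1\cdots q_k \text{ takes the point $1$ of the first piece to the point $q_k$ of the last piece.}
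\end{equation}

(D) {\em If $Y$ is a flat of rank at most $r-1$, then $R_Y$ acts trivially on every chain over $Y$ with at most six pieces.}
\medskip

Given a chain and a flat $Y$, we call a left coset of $Q_{Y\cap Y_s}$ in the $s$-th piece a {\em $Y$-cell}.

\begin{lemma}\label{l1}
Assume {\rm(A)--(D)}. Consider a chain over $X_I$, where $|I|\le r$, and a proper flat $Y\subset X_I$. Every $F(Y)$-orbit in the chain is a union of $Y$-cells $D_u,D_{u+1},\dots,D_w$, where $D_s$ lies in the $s$-th piece and meets $D_{s+1}$ for $s<w$. If there are at most six of these cells, then $R_Y$ acts trivially on the orbit.
\end{lemma}

\proof
Join two cells if they meet. By the definition of the action, the orbits are the unions of the connected components of this graph. Let two points $p,p'$ of a cell in the $s$-th piece both belong to the next piece. By (\ref{e2}),
$$p^{-1}p'\in Q_{Y\cap Y_s}\cap Q_{Y_s\cap Y_{s+1}}=Q_{Y\cap Y_s\cap Y_{s+1}},$$
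so they lie in one cell of the next piece. Thus a cell meets at most one cell of the next piece, and likewise at most one cell of the previous piece. This proves the first claim. It also shows that $D_s\cap D_{s+1}$ is a coset of $Q_{Y\cap Y_s\cap Y_{s+1}}$.

Suppose that $Y\subset Y_s$ for some $s$ with $u\le s\le w$. Then $D_s$ is a coset of $Q_Y$, on which $F(Y)$ acts by right multiplication. So $D_s$ is the whole orbit, and $R_Y$ acts trivially on it.

Otherwise all the flats $Y\cap Y_s$ are strictly contained in $Y$. Choose $p_{u-1}\in D_u$, $p_w\in D_w$, and $p_s\in D_s\cap D_{s+1}$ for $u\le s<w$. Identify $Q_{Y\cap Y_s}$ with $D_s$ by $h\mapsto p_{s-1}h$. The two gluing sets in $D_s$ are disjoint, since this holds in the original chain. Hence the orbit is isomorphic, as an $F(Y)$-set, to the chain over $Y$ with data $(Y\cap Y_s,\,p_{s-1}^{-1}p_s)$. Now (D) applies.
\endproof

\begin{lemma}\label{l2}
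There are subgroups $N_I$ satisfying {\rm(A)--(D)} with $r=n-1$.
\end{lemma}

\proof
For $r=0$ there is nothing to prove. Assume (A)--(D) for some $r<n-1$, and let $|U|=r+1$. For $i\in U$ put $I=U\setminus i$. Consider the elements of $F(X_I)$ which act trivially on all chains over $X_I$ with at most six pieces. There are finitely many such chains, and $P_I$ permutes them. So these elements form a normal subgroup of finite index in $F(X_I)\rtimes P_I$. Let $K_i$ be its preimage in $W_U$ under (\ref{e1}), and put
$$N_U=M_U\cap\bigcap_{i\in U}K_i .$$

We check (A). The definition is compatible with $\Sym(\Omega)$. Since $K_i$ maps into $F(X_I)$, we have $\pi_I(N_U)\le N_I$. Every $J\subsetneq U$ lies in some such $I$, so $\pi_J(N_U)\le N_J$. Further, $N_J\le M_J\le M_U$. If $i\notin J$, then $N_J\le N_I\le K_i$. If $i\in J$, then $N_J$ maps onto $R_{J\setminus i}$, and $X_{J\setminus i}$ is a proper flat of $X_I$. So $N_J\le K_i$ by Lemma \ref{l1}. Thus $N_J\le N_U$.

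Up to translation, the only new case of (C) and (D) is $Y=X_I$ with $|I|=r$. Here (D) holds because $N_U\le K_i$. Let $Z=gX_J$ be a proper flat of $X_I$. Then $R_Z\le R_I$, since $R_J\le R_I$ by (A) and $R_I$ is $P_I$-invariant. Applying (D) to the chain with the single piece $Q_Z$ gives $\rho_Z(R_I)\le R_Z$. So (C) holds, and (\ref{e2}) is available in $Q_{X_I}$.

It remains to check (B) for $X_U$. Take two flats with a common point. After a translation, this point is $v_i$ for some $i\in U$. Write $I=U\setminus i$ and $P_U=Q_{X_I}\rtimes P_I$. The stabilizer of $v_i$ is $P_I$, so a flat containing $v_i$ has the form $gX_{J\cup i}$ with $g\in P_I$ and $J\subset I$. Since $P_{J\cup i}=Q_{X_J}P_J$, the flats containing $v_i$ are precisely the sets
$$Z^+=Q_Z\cdot(\{v_i\}\cup Z),\qquad Z\text{ a flat of }X_I .$$
It suffices to prove that $Z_1^+\cap Z_2^+\subset(Z_1\cap Z_2)^+$, as the opposite inclusion is clear.

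Let $q_1z_1=q_2z_2$, where $q_s\in Q_{Z_s}$ and $z_s\in\{v_i\}\cup Z_s$. If this point has type $i$, then $z_1=z_2=v_i$. Otherwise, applying $\pi_I$ gives $z_1=z_2\in Z_1\cap Z_2$. Write $z=z_1$. The stabilizer of $z$ in $Q_{X_I}$ is $Q_Z$ for some flat $Z$. Indeed, for $z=v_i$ take $Z=\emptyset$. For $z=gv_j$ with $g\in P_I$ take $Z=gX_{I\setminus j}$, which works because $P_{U\setminus j}=Q_{X_{I\setminus j}}\rtimes P_{I\setminus j}$. Hence $q_2=q_1q$ with $q\in Q_Z$, and so $\rho_{Z_1}(q_2)=q_1\rho_{Z_1}(q)$. By (\ref{e2}), $\rho_{Z_1}(q_2)\in Q_{Z_1\cap Z_2}$, and $\rho_{Z_1}(q)\in Q_Z$ fixes $z$. Therefore $q_1z=\rho_{Z_1}(q_2)z\in(Z_1\cap Z_2)^+$.
\endproof

\proof[Proof of Theorem \ref{t2}.]
Take the subgroups given by Lemma \ref{l2}, and put
$$\Gamma(\Omega)=\big(W_\Omega/\langle\!\langle N_J: J\subsetneq\Omega\rangle\!\rangle\big)\rtimes\Sym(\Omega).$$
Since $N_J\le M_J$, the condition on the kernel holds. Fix $i\in\Omega$ and let $I=\Omega\setminus i$. Below, all flats are proper flats of $X_I$. By (\ref{e1}), the first factor of $\Gamma(\Omega)$ is $Q\rtimes P_I$, where
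$$Q=F(X_I)/\langle\!\langle R_Y: Y\text{ a flat}\rangle\!\rangle .$$
So it suffices to show that $Q$ is hyperbolic and residually finite.

By Lemma \ref{l1}, $Q$ acts on every chain over $X_I$ with at most six pieces. Chains with one piece show that each $Q_Y$ embeds in $Q$, with retraction $\rho_Y$. Thus (\ref{e2}) holds in $Q$.

Let $\mathcal N$ be the nerve of the covering of $Q$ by the left cosets of the subgroups $Q_Y$. Its vertex set is $\bigsqcup_YQ/Q_Y$, and a set of cosets spans a simplex if these cosets have a common element. This complex is locally finite, and $Q$ acts on it cocompactly with finite stabilizers. Singletons are flats, so by its presentation $Q$ is the free product of the groups $Q_Y$ amalgamated along their pairwise intersections. By \cite[Theorem 2.4]{AH}, this means that $\mathcal N$ is connected and simply connected.

We claim that $\mathcal N$ is flag. Let three cosets $T_s$ of the groups $Q_{Y_s}$, $s=1,2,3$, meet pairwise. We may assume that $T_1=Q_{Y_1}$ and $T_2=Q_{Y_2}$. Take $p\in T_1\cap T_3$ and $p'\in T_2\cap T_3$, so that $p'=pq$ with $q\in Q_{Y_3}$. By (\ref{e2}), the element $\rho_{Y_1}(p')=p\,\rho_{Y_1}(q)$ belongs to all three cosets. For a larger family of pairwise intersecting cosets, replace $T_1,T_2$ by the coset $T_1\cap T_2$ of $Q_{Y_1\cap Y_2}$ and use induction.

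Next, suppose that cosets $T_1,\dots,T_k$ of $Q_{Y_1},\dots,Q_{Y_k}$ form a cycle without diagonals, where $4\le k\le6$. With indices modulo $k$, choose $p_s\in T_s\cap T_{s+1}$, and put $q_s=p_{s-1}^{-1}p_s\in Q_{Y_s}$. Since $T_{s-1}\cap T_{s+1}=\emptyset$, the sets $p_{s-1}Q_{Y_{s-1}\cap Y_s}$ and $p_sQ_{Y_s\cap Y_{s+1}}$ are disjoint. This is condition (\ref{e3}), so we get a chain on which $Q$ acts. Its first and last pieces are disjoint, so (\ref{e4}) contradicts the equality $q_1\cdots q_k=1$.

Thus $\mathcal N$ is a connected, simply connected flag complex in which every cycle of length $4$, $5$ or $6$ has a diagonal. Such a complex is $7$-systolic, and its $1$-skeleton is hyperbolic by \cite[Theorem 2.1]{JS}. Hence $Q$ is hyperbolic.

Finally, let $1\ne g\in Q$. Write $g=q_1\cdots q_k$ with $q_s\in Q_{Y_s}$ and $k$ minimal. If $k=1$, then $g$ survives in the finite quotient $Q_{Y_1}$. Let $k\ge2$. By minimality, (\ref{e3}) holds and $q_k\notin Q_{Y_{k-1}\cap Y_k}$. So we get a chain, and by (\ref{e4}) a lift of $g$ acts on it non-trivially. We must check that the action factors through $Q$.

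Map the chain to $Q$ by sending the point $h$ of the $s$-th piece to $q_1\cdots q_{s-1}h$. This respects the identifications. Let $Y$ be a flat, and let $D_u,\dots,D_w$ be the cells of an $F(Y)$-orbit. Each cell is mapped into a coset of $Q_Y$, and consecutive cells meet, so all of them are mapped into the same coset. Hence
$$q_1\cdots q_{w-1}h'=q_1\cdots q_{u-1}hy$$
for some $h\in Q_{Y_u}$, $h'\in Q_{Y_w}$ and $y\in Q_Y$. Therefore $q_u\cdots q_w=h\cdot y\cdot(h'^{-1}q_w)$. By the minimality of $k$, the orbit has at most three cells, and Lemma \ref{l1} shows that $R_Y$ acts trivially on it. So $Q$ acts on this finite set, and $g$ acts non-trivially.
\endproof

For Theorem \ref{t3} we recall some properties of the first Grigorchuk group $\Gr$ \cite{Gri}. It is a torsion group of automorphisms of the rooted binary tree, generated by four involutions $\xi_1,\dots,\xi_4$. It is transitive on each level $\{0,1\}^m$. Every sequence in the orbit of $1^\infty$ has only finitely many zeros. The {\em inverted orbit} of a word in the generators is the set of points $g1^\infty$, where $g$ runs over the prefixes of the word. There is a constant $C_0$ such that for $R\ge1$ the words of length at most $R$
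\begin{itemize}
\item represent at most $\exp(C_0R^\alpha)$ elements of $\Gr$;
\item have at most $\exp(C_0R^\alpha)$ different inverted orbits, each with at most $C_0R^\alpha$ points.
\end{itemize}
For these estimates see \cite[Sections 1 and 4]{BE}, where right actions are used.

\proof[Proof of Theorem \ref{t3}.]
Identify $\Omega$ with $\mathbb Z/n\mathbb Z$, and put $L=(n+8)(n+1)+1$. Let
$$B=\Sym(\Omega)\times\{0,1,\dots,L\},\qquad \Omega_m=B\times\{0,1\}^{m+1},\qquad \eta=1^{m-1}01 .$$
For $\beta\in B$, let $p(\beta)=\{(\beta,1^m0),(\beta,1^m1)\}$. For an integer $k$, define two pairs in $\Omega$ and a transposition of $\Omega$ by
$$e_k=\{k,k+1\},\qquad f_k=\{k+1,k+3\},\qquad g_k=(k+4\ \ k+5).$$
Note that $g_kf_k=f_k$. The numbers $k=j(n+1)$, $1\le j\le n+8$, will be called {\em special}. They are of three kinds.
\begin{itemize}
\item For $1\le j\le4$ we call $k$ a $b$-number, and put $\xi(k)=\xi_j$.
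\item For $5\le j\le n+4$ we call $k$ a $c$-number. These numbers cover all residues modulo $n$, so the corresponding $g_k$ generate $\Sym(\Omega)$.
\item The last four are $d$-numbers. To them we assign the elements $t(k)=a,b,c,d$ of $A$, in this order.
\end{itemize}

We now define $\varphi=\varphi_m$. The group $\Sym(\Omega)$ acts on $\Omega_m$ by left multiplication on the first coordinate. For a pair $e\subset\Omega$, the images of $a_e,b_e,c_e$ are the following permutations of $\Omega_m$, which fix all points not mentioned.
\begin{itemize}
\item $\varphi(a_e)$ swaps $(\sigma,k-1,x)$ and $(\sigma,k,x)$ whenever $1\le k\le L$ and $\sigma e_k=e$.
\item $\varphi(b_e)$ sends $(\sigma,k,x)$ to $(\sigma,k,\xi(k)x)$ whenever $k$ is a $b$-number and $\sigma f_k=e$.
\item $\varphi(c_e)$ swaps $(\sigma,k,\eta)$ and $(\sigma g_k,k,\eta)$ whenever $k$ is a $c$-number and $\sigma f_k=e$.
\end{itemize}
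Finally, $\varphi(d_e)\in W_{\Omega_m}$ is the product of the commuting involutions $t(k)_{p(\sigma,k)}$ over all $d$-numbers $k$ and all $\sigma$ with $\sigma f_k=e$.

The points lying over $(\sigma,k)\in B$ are involved in at most three of these elements. Their pairs are among $\sigma e_k$, $\sigma e_{k+1}$ and $\sigma f_k$, and each of these pairs occurs with only one of the letters $a,b,c,d$. The three pairs are distinct, and all contain $\sigma(k+1)$. Consequently, the images of two different generators $t_e,t'_{e'}$ have disjoint supports if $e=e'$ or $e\cap e'=\emptyset$. All the images square to $1$, and the definition is $\Sym(\Omega)$-equivariant. So $\varphi$ is a homomorphism.

Let $J\subsetneq\Omega$. We show that $\varphi(M_J)=1$. Make $B$ into a graph. Join $(\sigma,k-1)$ to $(\sigma,k)$ if $\sigma e_k\subset J$. Join $(\sigma,k)$ to $(\sigma g_k,k)$ if $k$ is a $c$-number and $\sigma f_k\subset J$. Since $J$ omits a point of $\Omega$, the edges of the first kind form segments with fewer than $n$ vertices, and each segment contains at most one special number. So a component $E$ of the graph is either one segment, or two segments joined at a $c$-number.

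The restriction of $\varphi$ to $W_J$ is a product of commuting homomorphisms $\varphi_E$, where $\varphi_E$ is supported on $E\times\{0,1\}^{m+1}$. If $E$ contains no $d$-number, then $\varphi_E$ is a permutation action whose orbits have at most $2n$ points. Indeed, an orbit lies either in $E\times\{x\}$, or in $E\times\{x,\xi(k)x\}$ with $E$ a single segment. If $E$ contains a $d$-number $k$, then $E$ is a single segment. In this case the image of $\varphi_E$ lies in the group generated by $\Sym(E)$ and the elements $t(k)_{p(\beta)}$, $\beta\in E$. This group is $(\mathbb Z/2\mathbb Z)\wr\Sym(E)$, which embeds in $\Sym(2n)$. In both cases $\varphi_E(M_J)=1$.

\smallskip
(1) Let $H\le\Sym(\Omega_m)$ be generated by the images of all $a_e,b_e,c_e$. It is transitive: the $a_e$ let us change the second coordinate, the $b_e$ the third, and the $c_e$ the first. We prove that $H$ is primitive. Let $\sim$ be an invariant equivalence relation with more than one class. Call the sets $\{\sigma\}\times\{0,\dots,L\}\times\{x\}$ {\em lines}. They are paths whose edges are labelled by the pairs $\sigma e_k$.

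Adjacent points of a line are not equivalent. For suppose that a class $D$ contains two adjacent points. Since $e_{k-1}\ne e_{k+1}$, each $\varphi(a_e)$ either swaps these points or fixes one of them, and so preserves $D$. Then $D$ contains the whole line, including its endpoint, which is fixed by all $\varphi(b_e)$ and $\varphi(c_e)$. So $D$ is $H$-invariant, which is a contradiction.

It follows that if $y\sim y'$, then $\varphi(a_e)$ moves $y$ if and only if it moves $y'$. The same applies to all translates of the two points. So there is a label-preserving isomorphism between their lines which takes $y$ to $y'$. It is given either by $k\mapsto k$ or by $k\mapsto L-k$. The sequence of labels $\sigma e_k$ determines $\sigma$. Hence
\begin{equation}\label{e5}
(\sigma,k,x)\sim(\sigma',k',x')\quad\Longrightarrow\quad(\sigma',k')=(\sigma,k)\ \text{ or }\ k'=L-k .
\end{equation}
Take the $c$-number $k=5(n+1)$ and the point $y=(1,k,\eta)$. The number $L-k$ is not special. If $y'\sim y$ and $y'\ne y$, then by (\ref{e5}) the permutation $\varphi(c_{f_k})$ fixes $y'$. It sends $y$ to $(g_k,k,\eta)$, so $(g_k,k,\eta)\sim y$, contrary to (\ref{e5}). Thus the class of $y$ is a single point, and $H$ is primitive.

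The permutation $\varphi(c_{f_k})$ is non-trivial and moves at most $|B|$ points, a bound independent of $m$. By Jordan's theorem \cite[Section 3.3]{DM}, a primitive group containing such an element contains the alternating group once its degree is large enough. So $H\ge\Alt(\Omega_m)$ for large $m$.

Let $t\in\{a,b,c,d\}$. The product $z=\varphi(d_e)$ has a factor $t_p$. Take a pair $q$ disjoint from all pairs occurring in $z$, and let $\tau$ be a product of two transpositions which exchanges $p$ and $q$. Then $z\cdot\tau z\tau^{-1}=t_pt_q$. Conjugating by $\Alt(\Omega_m)$, we see that the image of $\varphi$ contains $t_pt_q$ for all disjoint pairs $p,q$. Passing through a third pair gives the same for arbitrary $p,q$.

Let $V$ be the subgroup generated by these elements, for all four letters $t$. If $t'$ is one of the letters and $o,o'$ are pairs with $o'$ disjoint from $p\cup q$, then conjugation of $t_pt_q$ by $t'_o$ has the same effect as conjugation by $t'_ot'_{o'}\in V$. So $V$ is normal in $W_{\Omega_m}$. The quotient is generated by four commuting involutions, hence is finite. The image of $\varphi$ contains $V$ and $\Alt(\Omega_m)$, so it has finite index.

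\smallskip
(2) The group $\Lambda=\Gr^B\rtimes\Sym(B)$ acts on $\Omega_m$. The images of the permutations and of the generators $a_e,b_e$ are induced by elements of $\Lambda$ which do not depend on $m$. Each of these elements either lies in $\Sym(B)$, or lies in $\Gr^B$ and has all its coordinates in $\{1,\xi_1,\dots,\xi_4\}$.

Consider a word $w$ of length at most $R$ in the standard generators. Let $\lambda_j\in\Lambda$ be the product of the elements corresponding to the letters of these kinds among the first $j$ letters of $w$. Let $\lambda$ be the last of the $\lambda_j$. Write $\lambda_j=(h_{j,\beta})_{\beta\in B}\,\tau_j$ with $\tau_j\in\Sym(B)$. For a fixed $\beta$, the $h_{j,\beta}$ are the prefixes of a word of length at most $R$ in $\xi_1,\dots,\xi_4$. Let $O_\beta$ be the inverted orbit of this word. Let $O\subset B\times\{0,1\}^m$ consist of the points $(\beta,x)$ such that $x$ is a prefix of a sequence in $O_\beta$.

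Moving the elements of $\Lambda$ to the right, we write $\varphi(w)$ as a product of conjugates $\lambda_j\varphi(c_e)\lambda_j^{-1}$ and $\lambda_j\varphi(d_e)\lambda_j^{-1}$, followed by $\lambda$. The conjugates of the second kind belong to the direct product of the groups $A_p$, where
$$p=\{(\beta,x0),(\beta,x1)\},\qquad (\beta,x)\in O .$$
The parent of $\eta$ in the tree is the sibling of $1^m$, and tree automorphisms preserve siblings. So the conjugates of the first kind are permutations of the set
$$O'=\{(\beta,\bar x0),(\beta,\bar x1):(\beta,x)\in O\},$$
where $\bar x$ is $x$ with its last letter changed.

For a given $R$, only finitely many sequences occur in the sets $O_\beta$, and each has finitely many zeros. So for large $m$, all words $x$ with $(\beta,x)\in O$ end in $1$, for every $w$ of length at most $R$. Then $O'$ is disjoint from all the pairs $p$ above. Hence
\begin{equation}\label{e6}
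\varphi(w)\in\Delta_O\,\lambda,\qquad\text{where }\ \Delta_O=\Sym(O')\times\prod_pA_p
\end{equation}
is a finite group of order $(2|O|)!\,16^{|O|}$.

Put $\ell=C_0|B|R^\alpha$. Then $|O|\le\ell$. There are at most $\exp(\ell)$ possibilities for $O$, and at most $|B|!\exp(\ell)$ possibilities for $\lambda$. So (\ref{e6}) leaves at most $\exp(CR^\alpha\log R)$ possibilities for $\varphi(w)$, where $C$ depends on $n$ only.

\smallskip
(3) Represent $g$ by a word $w$. The corresponding element $\lambda\in\Lambda$ does not depend on $m$, and has finite order $k$ because $\Gr$ is a torsion group. Applying (\ref{e6}) to $w^k$, we see that for large $m$ the element $\varphi_m(g)^k$ lies in a finite group $\Delta_O$.
\endproof

\begin{remark}\rm
Dru\c{t}u and Sapir \cite{DS} proved that if a finitely generated group satisfies a non-trivial identity and is not virtually cyclic, then none of its asymptotic cones has a cut point. Theorem \ref{t1} shows that the identity cannot be replaced by subexponential growth, even for residually finite torsion groups.
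\end{remark}

\begin{remark}\rm
Large finite subgroups are essential in our construction, and we do not know whether there is a torsion-free lacunary hyperbolic group of intermediate growth. We also do not know whether, for some $\theta<1$, a lacunary hyperbolic group which is not virtually cyclic can satisfy $v_{G,S}(r)\le\exp(r^\theta)$ for all large $r$.
\end{remark}

\begin{thebibliography}{OOS}

\bibitem[AH]{AH} H. Abels, S. Holz, Higher generation by subgroups. J. Algebra 160 (1993), 310--341.

\bibitem[BE1]{BE} L. Bartholdi, A. Erschler, Growth of permutational extensions. Invent. Math. 189 (2012), 431--455; arXiv:1011.5266.

\bibitem[BE2]{BE2} L. Bartholdi, A. Erschler, Ordering the space of finitely generated groups. Ann. Inst. Fourier 65 (2015), 2091--2144.

\bibitem[Ch]{Ch} C. Chou, Elementary amenable groups. Illinois J. Math. 24 (1980), 396--407.

\bibitem[DM]{DM} J. D. Dixon, B. Mortimer, {\it Permutation groups}. Graduate Texts in Mathematics 163, Springer, 1996.

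\bibitem[DS]{DS} C. Dru\c{t}u, M. Sapir, Tree-graded spaces and asymptotic cones of groups. Topology 44 (2005), 959--1058.

\bibitem[Gri]{Gri} R. I. Grigorchuk, Degrees of growth of finitely generated groups and the theory of invariant means. Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.

\bibitem[Gro]{Gr} M. Gromov, Groups of polynomial growth and expanding maps. Publ. Math. IH\'ES 53 (1981), 53--73.

\bibitem[JS]{JS} T. Januszkiewicz, J. \'Swi\k{a}tkowski, Simplicial nonpositive curvature. Publ. Math. IH\'ES 104 (2006), 1--85.

\bibitem[KP]{KP} M. Kassabov, I. Pak, Groups of oscillating intermediate growth. Ann. of Math. 177 (2013), 1113--1145.

\bibitem[OOS]{OOS} A. Yu. Olshanskii, D. V. Osin, M. V. Sapir, Lacunary hyperbolic groups (with an appendix by M. Kapovich and B. Kleiner). Geom. Topol. 13 (2009), 2051--2140.

\bibitem[OS]{OS} A. Yu. Olshanskii, M. V. Sapir, On $k$-free-like groups. arXiv preprint, November 2008.

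\bibitem[Os]{Os} D. V. Osin, Algebraic entropy of elementary amenable groups. Geom. Dedicata 107 (2004), 133--151.

\bibitem[Ot]{Ot} M. Otto, Acyclicity in finite groups and groupoids. arXiv:1806.08664.

\bibitem[SS]{SS} R. Sauer, E. Schesler, Non-uniform exponential growth and the decay of growth rates in growing dimensions. arXiv:2605.30163, 2026.

\end{thebibliography}
\end{document}
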